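# Cutoff for the cyclic-to-random shuffle, and a one-card criterion for semi-random transpositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cyclic-to-random transposition shuffle has cutoff at time $(0.16187\ldots)\,n\log n$, with window $n$ and an explicit profile. This proves a conjecture of Mossel, Peres and Sinclair. More generally, for every deterministic sequence of left-hand positions, we show that the mixing window is $O(n)$ and that it is located by one-card quantities. As a consequence, some semi-random transposition shuffles mix in $O(n)$ steps, which answers a second question of Mossel, Peres and Sinclair in the negative.

## 1. Introduction

Fix positions $L_1,L_2,\ldots\in[n]$, and let $R_1,R_2,\ldots$ be independent and uniform on $[n]$. The *semi-random transposition shuffle* is
$$\sigma_0=\mathrm{id},\qquad \sigma_t=(L_t\;R_t)\,\sigma_{t-1}.$$
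Thus $\sigma_t(x)$ is the position of the card that started at $x$. We say that $L_t$ is *visited* at time $t$. Let $d(t)$ be the total variation distance of $\sigma_t$ from uniform, and let $t_{\rm mix}(\varepsilon)=\min\{t:d(t)\le\varepsilon\}$. Let $t^K_{\rm mix}(\varepsilon)$ be the corresponding time for the joint positions of the worst set of $K$ cards. The *cyclic-to-random* shuffle has $L_t\equiv t \pmod n$.

### Previous results

The cyclic shuffle is due to Thorp [15], and Aldous and Diaconis [1] asked for its mixing time in 1986. Mironov [9] used it as a model of the cipher RC4 and proved an $O(n\log n)$ upper bound.

Mossel, Peres and Sinclair [11] gave the lower bound $(0.123+o(1))\,n\log n$. They conjectured cutoff and asked for the constant. They also asked whether every semi-random transposition shuffle needs $cn\log n$ steps.

Saloff-Coste and Zúñiga [13] and Ganapathy [6] proved the upper bound $n\log n+O(n)$ for every $L$. This is sharp for constant $L$.

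Pymar [12] proved $t^K_{\rm mix}(1/4)\le 0.5006\,n(\log K+C)$ for the cyclic shuffle when $K=o(\sqrt{n/\log n})$. He asked whether this shuffle has partial or full cutoff, and whether partial mixing determines full mixing in general. To my knowledge these were the best available bounds; see also the recent account in [10].

### New results

Let $\zeta=2.08884\ldots+7.46148\ldots\mathrm i$ be the solution of $e^\zeta=1+\zeta$ in the open upper half-plane with least real part. Put $\xi=\operatorname{Re}\zeta$, and let $\Phi$ be the standard normal distribution function.

**Theorem 1.** *Consider the cyclic-to-random shuffle, and fix $0<\varepsilon<1$.*

*(a) We have*
$$t_{\rm mix}(\varepsilon)=\frac{n\log n}{2(1+\xi)}+O_\varepsilon(n).$$
*More precisely, uniformly in $t$,*
$$d(t)=2\Phi\Big(\tfrac12\sqrt{h_n(t)}\Big)-1+o(1),\qquad h_n(t)=\frac n2\,e^{-2(1+\xi)t/n}\Big(\frac{|\zeta|^2}{\xi^2}+\cos\frac{2t\operatorname{Im}\zeta}{n}\Big).$$

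*(b) Uniformly in $1\le K\le n$, we have $t^K_{\rm mix}(\varepsilon)=\dfrac{n\log K}{2(1+\xi)}+O_\varepsilon(n)$.*

Because of the cosine, the profile inside the window oscillates periodically in $\log n$.

For general $L$, let $U_t$ be the set of positions not visited by time $t$, and define
$$D_t(x,y)=\mathbb P(\sigma_t(x)=y)-\frac1n,\qquad H_t=n\sum_{x\ne y}D_t(x,y)^2+|U_t|e^{-t/n},\qquad t_*=\min\{t:H_t\le1\}.$$

**Theorem 2.** *There is an absolute constant $C$ such that, for every $n\ge2$, every deterministic $L$ and every $r\ge0$,*
$$d(t)\le Ce^{-r/2}\ \text{ if } t\ge t_*+rn,\qquad d(t)\ge1-Ce^{-r}\ \text{ if } t\le t_*-rn .$$
*Hence $t_{\rm mix}(\varepsilon)=t_*+O_\varepsilon(n)$, and cutoff holds whenever $t_{\rm mix}(1/4)/n\to\infty$.*

**Theorem 3.** *(a) Let $L$ be a concatenation of independent uniform orderings of $[n]$. With probability $1-O(1/n)$ over $L$, we have $d(t)\le Ce^{-t/2n}$ for all $t$. The same bound holds for the law averaged over $L$.*

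*(b) For any integers $n\le T_n\le n\log n$, some deterministic $L$ has $t_{\rm mix}(\varepsilon)=T_n+O_\varepsilon(n)$.*

### Method

The couplings in [11, 12] compare $k$ cards with $k$ independent cards. They fail once $k$ exceeds $\sqrt n$, because the cards then interact. We instead expand the $k$-card operator exactly, on functions that have mean zero in each coordinate. Each card that interacts contributes its own small factor, and this remains true for $k$ up to a constant times $n$ (Section 5). The exchanges among the $k$ cards form another semi-random shuffle, on $k$ labels. A count of factorizations (Section 3) controls both this auxiliary shuffle and the remaining large representations.

**Conventions.** We write $s=t/n$ and $q=1-1/n$. The letters $C,c$ denote positive absolute constants that may change from line to line. We fix $\gamma=1/3200$, and $\delta>0$ is a sufficiently small absolute constant. Outside Section 3 we assume that $n$ is large, since bounded $n$ only affects constants. The norm $\|\cdot\|$ is Euclidean for vectors and Hilbert–Schmidt for matrices. Row $x$ of a matrix $X$ is written $X_x$.

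## 2. Fourier preliminaries

For $\lambda\vdash n$, let $d_\lambda$ be the dimension of the corresponding orthogonal irreducible representation. Call $n-\max(\lambda_1,\lambda_1')$ the *level* of $\lambda$. For a probability measure $\nu$ on $S_n$, put
$$\chi_k(\nu)=\sum_{\lambda\text{ of level }k}d_\lambda\|\hat\nu(\lambda)\|^2 .$$
As in [4], Cauchy–Schwarz and Plancherel give
$$4\|\nu-\mathrm{Unif}\|_{\rm TV}^2\le n!\,\|\nu\|^2-1=\hat\nu(\mathrm{sgn})^2+\sum_{k\ge1}\chi_k(\nu).\tag{2.1}$$

One step of the shuffle acts in $\lambda$ as a symmetric matrix with eigenvalues $(\lambda_i-i+1)/n$, where $i$ ranges over the rows that end in a corner [5]. Therefore
$$\text{each further step multiplies $\chi_k$ by at most } e^{-2k/n}.\tag{2.2}$$

Let $\Omega_k$ be the set of $k$-tuples of distinct positions. We extend functions on $\Omega_k$ by zero to $[n]^k$. Let $W_k\subset\mathbb R^{\Omega_k}$ consist of the functions whose sum over any one coordinate vanishes. It is invariant under $S_n$ and under permutations of the coordinates. For $\sigma\sim\nu$, put
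$$T^+f(x)=\mathbb Ef(\sigma x),\qquad T^-f(x)=\mathbb E[\mathrm{sgn}(\sigma)f(\sigma x)].$$

By Young's rule, $\lambda=(n-k,\bar\lambda)$ occurs $d_{\bar\lambda}$ times in $\mathbb R^{\Omega_k}$ and does not occur in $\mathbb R^{\Omega_{k-1}}$. So all its copies lie in $W_k$. Also $d_\lambda\le\binom nk d_{\bar\lambda}$, and twisting by the sign transposes $\lambda$. Hence
$$\chi_k(\nu)\le\binom nk\Big(\|T^+|_{W_k}\|^2+\|T^-|_{W_k}\|^2\Big).\tag{2.3}$$
In particular $\chi_k\le2n^{2k}$ always. Together with (2.1) and (2.2), this recovers the known bound
$$d(t)\le Cne^{-s}.\tag{2.4}$$

## 3. A collision bound

**Lemma 3.1.** *Let $n\ge1$, and let $B$ be the set of positions visited by time $t$. The law of the restriction $\sigma_t|_B$ has squared norm at most $C^nn^{-|B|}$, whatever the value of $t$.*

*Proof.* **Forests.** Fix a permutation $\sigma$ and a sequence $l_1,\dots,l_m$. We claim that at most $16^n$ sequences $r_1,\dots,r_m$ satisfy $(l_m\,r_m)\cdots(l_1\,r_1)=\sigma$ with the edges $\{l_i,r_i\}$ forming a forest. We use a plane-tree encoding in the spirit of [3, 7].

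The transpositions of a tree multiply to a cycle on its vertices, so the trees correspond to the cycles of $\sigma$. Root each tree at its least vertex, order the trees by their roots, and order the children of each vertex by the times of their edges. Record:

- the unlabelled plane forest (at most $4^n$ choices);
- which end of each edge is $l_i$ (at most $2^n$ choices);
- whether each edge is earlier or later than its parent edge, if it has one (at most $2^n$ choices).

The record gives the time order of the edges at each vertex. Disjoint transpositions commute, so it determines the product as a permutation of the unlabelled vertices. Comparing this with $\sigma$, starting from the roots, recovers all labels. Finally, the edges with left end $x$ receive the times $\{i:l_i=x\}$ in order. This proves the claim.

**The case $B=[n]$.** Let $\kappa_u$ be the number of components of the graph on $[n]$ with edges $\{L_v,R_v\}$, $v\le u$. Let $I=\{u\le t:\kappa_u<\kappa_{u-1}\}$, so that $|I|=n-\kappa_t$.

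Fix a set $J$ and the values $R_u$ for $u\notin J$. Let $g_u$ be the ordered product of the transpositions at the times $v\le u$ with $v\notin J$. Then $g_t^{-1}\sigma_t$ is the ordered product of the transpositions $(g_u^{-1}L_u\;\,g_u^{-1}R_u)$, $u\in J$, and their left ends are fixed. On the event $I=J$, each $g_u$ preserves the components present at time $u-1$, so these conjugated edges form a forest. The claim gives
$$\mathbb P(\sigma_t=\sigma,\ I=J)\le16^nn^{-|J|}.$$
Thus the law $\mu$ of $\sigma_t$ satisfies $\|\mu\|\le\sum_J\big(16^nn^{-|J|}\,\mathbb P(I=J)\big)^{1/2}$. By Cauchy–Schwarz,
$$\|\mu\|^2\le16^nn^{-n}\;\mathbb E\Big[n^{\kappa_t}\prod_{u\in I}e^{u/2n}\Big]\prod_{u\ge1}\big(1+e^{-u/2n}\big).$$
The last product is at most $e^{2n}$.

Condition on the values of $R_u$ at the $n$ times of first visits. At any other time $u$, the number of components drops with conditional probability at least $(\kappa_{u-1}-1)/n$. Hence
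$$2^{\kappa_v}\exp\Big(\sum_{u\le v,\ u\text{ not a first visit}}\frac{\kappa_{u-1}-1}{2n}\Big)$$
is a supermartingale. Since $\sum_{u\in I}u\le\sum_{u\le t}(\kappa_{u-1}-1)$, the conditional mean of $\prod_{u\in I}e^{u/2n}$ is at most $2^ne^{n/2}$.

The first visits define a uniform random map $[n]\to[n]$, and $\kappa_t$ is at most its number of cycles. Summing over the set of cyclic points,
$$\mathbb E\,n^{\#\text{cycles}}\le\sum_j\binom nj n^{-j}\,n(n+1)\cdots(n+j-1)\le3^n .$$
So $\|\mu\|^2\le C^nn^{-n}$.

**General $B$.** Let $j=n-|B|$, and let $\rho$ be an independent uniform permutation of $B^c$. By the Fisher–Yates construction, $\rho$ is the outcome of one visit to each position of $B^c$, conditioned on an event of probability $j!/n^j\ge e^{-n}$. By the previous case, the law of $\sigma_t\rho$ has squared norm at most $e^{2n}C^nn^{-n}$. The squared norm for $\sigma_t|_B$ is exactly $j!$ times as large, and $j!\le n^j$. ∎

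## 4. Paths

Let $P^{(i)}$ be the one-card transition matrix of a step that visits $i$. If $f$ has mean zero, then
$$P^{(i)}f(i)=0,\qquad P^{(i)}f(x)=q\Big(f(x)+\frac{f(i)}{n-1}\Big)\quad(x\ne i).\tag{4.1}$$
Equivalently, on such functions $P^{(i)}$ is $q$ times the orthogonal projection onto $\{f:f(i)=0\}$.

A *path* is a sequence of positions $\omega(u)$ in which each step $u$ is one of the following:

- a *rest*: $\omega(u-1)=\omega(u)\ne L_u$;
- a *jump*: $\omega(u-1)\ne L_u=\omega(u)$;
- a *stall*: $\omega(u-1)=\omega(u)=L_u$.

The weight of a path is the product of the weights of its steps, and rests have weight 1.

**Lemma 4.1.** *Suppose that jumps have weights in $[0,(1+\gamma)/n]$ and stalls have weights in $[0,\gamma]$. On any interval of $\ell n$ steps:*

*(a) the paths from $x$ have total weight at most $Ce^{\ell/10}$;*

*(b) the paths from $x$ to $y$ with at least one jump have total weight at most $Ce^{\ell/10}/n$;*

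*(c) if the jump weights at $m$ given times are multiplied by $\Lambda\ge1$, then (a) holds with an extra factor $(1+C\Lambda/n)^m$.*

*Proof.* We may take jump weight $\theta=(1+\gamma)/n$ and stall weight $\gamma$. First let $\ell\le100$. Let $f_u(x)$ be the total weight of the paths from $x$ at time $u$ to the end of the interval. Put $b_u=f_u(L_u)$ and $M=\theta\sum_ub_u$. At the end of the interval $f\equiv1$, and
$$f_{u-1}(L_u)=\gamma b_u,\qquad f_{u-1}(x)=f_u(x)+\theta b_u\quad(x\ne L_u).$$
Thus $f_u\le1+M$ and $\sum_xf_u(x)\le n(1+2\gamma M)$ throughout. Moreover,
$$\|f_{u-1}\|^2\le\|f_u\|^2-\tfrac12b_u^2+2\theta b_u\,n(1+2\gamma M).$$
Summing gives $\sum b_u^2\le2n+4nM(1+2\gamma M)$. By Cauchy–Schwarz,
$$M^2\le100n\theta^2\sum b_u^2\le400+800M+M^2/2.$$
So $1+M\le1602<e^{10}$. Cutting a longer interval into blocks of $100n$ steps proves (a).

For (b), split the path at its last jump. This happens at a visit to $y$, and the path stalls at every later visit to $y$. The total weight is therefore at most $Ce^{\ell/10}\theta\sum_{j\ge0}\gamma^j$.

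For (c), write each enlarged weight as the old weight plus an excess of at most $2\Lambda/n$. Cut the path at the jumps that use the excess, and apply (a) to each piece. ∎

Given jump weights $\vartheta=(\vartheta_u)_{u\le t}$ in $[0,(1+\gamma)/n]$, define
$$D^\vartheta(x,y)=q^t\sum_{\omega\text{ from }x,\text{ no stalls}}\mathrm{wt}(\omega)\Big(\mathbf 1_{\omega(t)=y}-\frac1n\Big).$$
By (4.1), $D^\vartheta=D_t$ when $\vartheta\equiv1/(n-1)$. Lemma 4.1 gives
$$D^\vartheta(x,y)=q^t\,\mathbf 1_{x=y\in U_t}+O(e^{-0.9s}/n).\tag{4.2}$$
Splitting paths at time $u$, it also gives
$$|\partial D^\vartheta(x,y)/\partial\vartheta_u|\le Ce^{-0.9s}\big(1/n+\mathbf 1\{u\text{ is the last visit to }y\}\big).$$
These two estimates give two bounds on $|D^\vartheta(x,y)-D^{\vartheta'}(x,y)|$. Multiplying the bounds and summing over $y$,
$$\|D^\vartheta_x-D^{\vartheta'}_x\|^2\le\frac Cn\,e^{-1.8s}\sum_u|\vartheta_u-\vartheta_u'|.\tag{4.3}$$

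The next lemma shows that forbidding simultaneous jumps has little effect. The proof uses the inclusion–exclusion familiar from cluster expansions.

**Lemma 4.2.** *Suppose that $U_t=\emptyset$, that $p\le k\le\delta n$, and that $0\le\vartheta_u\le(1+\gamma/2)/n$. For $x,y\in\Omega_p$, let*
$$G(y)=q^{tp}\sum\prod_{j=1}^p\mathrm{wt}(\omega_j)\Big(\mathbf 1_{\omega_j(t)=y_j}-\frac1n\Big),$$
*where the sum is over stall-free paths $\omega_j$ from $x_j$, no two of which jump at the same time. Then*
$$G(y)=\sum_{S\subseteq[p]}G_S(y_S)\prod_{j\notin S}D^\vartheta(x_j,y_j),\qquad G_\emptyset=1,\qquad|G_S|\le\Big(\frac{Ce^{-0.9s}}n\sqrt{\frac kn}\Big)^{|S|}.$$

*Proof.* Let $\iota_S$ be the indicator that no two paths indexed by $S$ jump together, and put $\psi_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\iota_{S'}$. Then $\iota_{[p]}=\sum_S\psi_S$, which gives the decomposition. We have $|\psi_S|\le2^{|S|}$. Also $\psi_S=0$ unless every path in $S$ shares a jump time with another path in $S$.

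Let $l_j$ be the time of the last visit to $y_j$; these times are distinct. For $j\in S$, call a jump of $\omega_j$ *costly* if its time lies in
$$\mathcal T_j=\big(\{l_i:i\in S\}\cup\{\text{jump times of }\omega_i: i\in S,\ i<j\}\big)\setminus\{l_j\}.$$
At a shared time, all the jumps but at most one are costly. So $\psi_S\ne0$ forces at least $|S|/2$ costly jumps. For any $\Lambda\ge1$, we may therefore replace $|\psi_S|$ by $2^{|S|}\Lambda^{-|S|/2}$, provided we multiply the weight of each costly jump by $\Lambda$.

Bound $|\mathbf 1_{\omega_j(t)=y_j}-1/n|$ by $\mathbf 1_{\omega_j(t)=y_j}+1/n$, and sum over the paths in decreasing order of $j$. A path that ends at $y_j$ makes its last jump at $l_j$, and this jump is not costly. By Lemma 4.1(c), the sum over $\omega_j$ is thus at most
$$Cn^{-1}e^{s/10}(1+C\Lambda/n)^{|\mathcal T_j|}.$$
Choose $\Lambda=cn/k$ so that $1+C\Lambda/n\le e^{\gamma/4k}$. Then $\Lambda\ge1$ if $\delta$ is small. Up to a constant, the last factor in the display is absorbed by multiplying the jump weights of the earlier paths by $e^{\gamma/4k}$. Over the whole procedure, the jump weights (apart from the factor $\Lambda$) stay below $e^{\gamma/4}(1+\gamma/2)/n\le(1+\gamma)/n$. So Lemma 4.1 applies at every stage, and the bound on $G_S$ follows. ∎

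## 5. The main estimate

To handle unvisited positions later, we need a slightly more general process. A *delayed shuffle* is specified by:

- a sequence $L_1,\dots,L_t$ that visits every position;
- a set $U\subseteq[n]$ and integers $u_x\ge0$, with $u_x=0$ for $x\notin U$, such that $x$ is not visited at any time $u\le u_x$;
- forbidden sets $F_u\subseteq\{x:u_x\ge u\}$.

The $R_u$ are now independent and uniform on $[n]\setminus F_u$. We require
$$\sum_{x\in U}e^{u_x/2n}\le\delta n.\tag{5.1}$$
The case $U=\emptyset$ is an ordinary shuffle that visits every position, and this case suffices for Theorem 1.

Let $D$ be the matrix $D_t$ of the *ordinary* shuffle with the same sequence $L$. Put
$$a_x=e^{-0.9(t-u_x)/n},\qquad\alpha=\sum_{x\in U}a_x^2,\qquad\eta_x^2=\frac k{n^2}(e^{-s}+\alpha)+\frac{a_x^2}n\mathbf 1_{x\in U}.$$
Set $\tau=0$ when treating $T^+$, and $\tau=2$ when treating $T^-$.

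**Proposition 5.1.** *Consider a delayed shuffle, and let $1\le k\le\delta n$. For each $x\in\Omega_k$ there are vectors $V^\pm_x\in\mathbb R^{\Omega_k}$ such that $T^\pm f(x)=\langle V_x^\pm,f\rangle$ for all $f\in W_k$, and*
$$\|V_x^\pm\|\le q^{\tau t}\,C^k\prod_{j=1}^k\big(\|D_{x_j}\|+\eta_{x_j}\big).\tag{5.2}$$
*Consequently,*
$$\chi_k\le\Big[C\Big(\frac{n\|D\|^2}k+e^{-s}+\alpha\Big)\Big]^k.\tag{5.3}$$

*Proof.* The bound (5.3) follows from (5.2), (2.3) and $\binom nk\le(en/k)^k$. We prove (5.2).

**Step 1: an exact expansion.** Let $n_u=n-|F_u|$ and $P_uf(x)=\mathbb Ef((L_u\,R_u)x)$. Up to sign, $T^\pm$ is the product $(P_1-\tau/n_1)\cdots(P_t-\tau/n_t)$, and each factor preserves $W_k$.

Let $f\in W_k$. Write $x^{j\to y}$ for $x$ with its $j$th coordinate replaced by $y$, and let $k'$ be the number of coordinates of $x$ outside $F_u$. If no coordinate equals $L_u$, then
$$(n_uP_u-\tau)f(x)=(n_u-k'-\tau)f(x)+\sum_{j:\,x_j\notin F_u}f(x^{j\to L_u}).$$
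If $x_j=L_u$, then, because the sum of $f$ over coordinate $j$ vanishes,
$$(n_uP_u-\tau)f(x)=\sum_{l\ne j:\,x_l\notin F_u}f(x\circ(j\,l))-\tau f(x)-\sum_{y\in F_u\setminus\{x_1,\dots,x_k\}}f(x^{j\to y}).$$

We iterate these identities, keeping the permutations of coordinates separate from the changes of position. This produces $k$ *lines* $\omega_1,\dots,\omega_k$ starting from $x_1,\dots,x_k$. A line is a path that may not jump out of $F_u$ at step $u$, and that has one more kind of step: a *dive* from $L_u$ to a point of $F_u$. The lines occupy distinct positions at all times, and at each step at most one line does not rest.

Let $k_u$ be the number of lines with $\omega_j(u-1)\notin F_u$, and put $\theta_u=1/(n_u-k_u-\tau)$. For small $\delta$ we have $\theta_u\le(1+\gamma/2)/n$. The iteration gives
$$T^\pm f(x)=(\pm1)^t\sum_\omega(-1)^{\#\text{dives}}\prod_{u\le t}\Big(1-\frac{k_u+\tau}{n_u}\Big)\prod_{\text{non-rest steps }u}\theta_u\;\sum_{\pi\in S_k}p_\omega(\pi)\,f(\omega(t)\circ\pi).\tag{5.4}$$
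Here $p_\omega$ is a product in the group algebra of $S_k$, with one factor for each stall and later factors on the left. A stall of line $j$ at time $u$ contributes $\sum_l(j\,l)-\tau$, where $l$ runs over the other lines outside $F_u$. Hence
$$|p_\omega(\pi)|\le(2k)^{\#\text{stalls}}\;\bar p(\pi),\tag{5.5}$$
where $\bar p$ is the law of the semi-random shuffle on $[k]$ whose left hand visits the stalling lines, in the order of their stalls.

Call a line *plain* if it starts outside $U$ and neither stalls nor dives. Otherwise call it *marked*. Since $f\in W_k$,
$$f(\omega(t)\circ\pi)=\sum_{z\in\Omega_k}f(z\circ\pi)\prod_{j\text{ marked}}\mathbf 1_{\omega_j(t)=z_j}\prod_{j\text{ plain}}\Big(\mathbf 1_{\omega_j(t)=z_j}-\frac1n\Big).$$
Substitute this into (5.4), and let $V_x^\pm(y)$ be the coefficient of $f(y)$.

**Step 2: the plain lines.** A plain line never lies in a current forbidden set. So $k_u$, $\theta_u$ and $p_\omega$ depend only on the marked lines. The first product in (5.4) is at most $q^{\tau t}\prod_uq^{k_u}$. We set the factor $q^{\tau t}$ aside, and give each line a factor $q$ for every step $u$ that it begins outside $F_u$.

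Fix the marked lines, and suppose that they take $r$ non-rest steps in total. The only constraints on the plain lines are that they do not jump at these $r$ times and do not jump together. Indeed, distinctness of positions then follows, because a line sitting at $L_u$ cannot rest at step $u$.

The sum over the plain lines is therefore the function $G$ of Lemma 4.2, with $\vartheta_u=0$ at those $r$ times and $\vartheta_u=\theta_u$ otherwise. We have
$$\sum_u\Big|\vartheta_u-\frac1{n-1}\Big|\le\frac Cn\Big(sk+r+\sum_{z\in U}\frac{u_z}n\Big),\qquad e^{-1.8s}\sum_{z\in U}\frac{u_z}n\le\alpha .$$
By (4.3), for every position $z$,
$$\|D^\vartheta_z-D_z\|^2\le C\eta_z^2(1+r/k)\le C\eta_z^2e^{\gamma r/2k}.$$
Lemma 4.2 now gives
$$\|G\|\le e^{\gamma r/4}\prod_{j\text{ plain}}\big(\|D_{x_j}\|+C\eta_{x_j}\big).\tag{5.6}$$

**Step 3: one marked line.** Distribute the factors $e^{\gamma r/4}$ and $(2k)^{\#\text{stalls}}$ among the steps of the marked lines. Each marked line $\omega$ then has absolute weight at most $\mathrm{WT}(\omega)$, defined as the product of:

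- $(1+\gamma)/n$ for each jump;
- $\beta:=4k/n\le\gamma$ for each stall;
- $2/n$ for each dive;
- $q$ for each step $u$ begun outside $F_u$.

In this step $x$ and $y$ denote single positions. Let $M(x,y)$ be the total $\mathrm{WT}$ of the marked lines from $x$ to $y$ that jump or dive at least once. We claim that
$$\|M_x\|\le C\eta_x.\tag{5.7}$$

First consider dive-free pieces that start from a position $z$ at a given time $v\le u_z$ and run until time $t$. The piece without jumps ends at $z$ and stalls at least once, so its weight is at most $\beta a_z$.

The pieces with a jump that end at $y$ have total weight at most $Ca_z/n$. If the first jump comes after $u_z$, this follows from Lemma 4.1(b) on $(u_z,t]$. If it comes at a time $u\le u_z$, the piece is never in a forbidden set afterwards, so these pieces contribute at most
$$\sum_{u\le u_z}\frac2n\,q^{t-u}\Big(\frac Cne^{(t-u)/10n}+\mathbf 1_{L_u=y}\,\gamma^{\#\{\text{visits to $y$ after }u\}}\Big)\le\frac{Ca_z}n .$$
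A dive-free marked line from $x\notin U$ must stall, so for these lines we gain a further factor $\beta/\gamma$.

Next consider the part of a line before its last dive. Let $m_u$ be the total weight of all lines from $x$ up to time $u$, and let $m'_u$ be the part of $m_{u-1}$ located at $L_u$. The total weight of one step is at most $1+\gamma/n$ from a position other than $L_u$. From $L_u$ it is at most $\beta+2|U|/n\le1/2$. So $m_u\le(1+\gamma/n)m_{u-1}-m'_u/2$, which gives
$$\sum_{u\le v}m'_u\le2e^{\gamma v/n}.$$
A dive into $z$ occurs by time $u_z$. Splitting lines at their last dive, if there is one, we obtain
$$M(x,y)\le\frac Cn\Big[a_x(\mathbf 1_{x\in U}+\beta)+\frac1n\sum_{z\in U}e^{\gamma u_z/n}a_z+\beta\,\mathbf 1_{y\in U}\,e^{\gamma u_y/n}a_y\Big].$$
By (5.1), $\sum_{z\in U}e^{2\gamma u_z/n}\le n$. Using Cauchy–Schwarz on the middle term,
$$\|M_x\|^2\le C\Big[\frac{a_x^2}n(\mathbf 1_{x\in U}+\beta^2)+\frac\alpha{n^2}+\frac{\beta^2\alpha}n\Big]\le C\eta_x^2 .$$
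This proves (5.7).

**Step 4: summation.** Divide the indices of the marked lines into three classes:

- $B_0$: lines that stall, but never jump or dive;
- $B_1$: lines that stall, and also jump or dive;
- $B_2$: lines that never stall. These must jump or dive, since every position is visited.

Put $B=B_0\cup B_1$. At the cost of a factor $8^k$, we may fix the three classes and the set $\pi^{-1}(B)$.

Fix also the lines $\omega_B$ and the permutation $\pi$, and sum over all the other lines. Different endpoint vectors for the lines in $B_2$ give disjoint supports. By (5.5)–(5.7), the resulting vector $V_{\omega_B,\pi}$ satisfies
$$\|V_{\omega_B,\pi}\|\le Z\,\bar p(\pi)\prod_{j\in B}\mathrm{WT}(\omega_j),\qquad Z=C^k\prod_{j\text{ plain}}\big(\|D_{x_j}\|+\eta_{x_j}\big)\prod_{j\in B_2}\eta_{x_j}.$$
Here $\bar p$ depends only on $\omega_B$. The vector is supported on
$$\{y:\ y_{\pi^{-1}(j)}=\omega_j(t)\text{ for all }j\in B\}.$$

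For fixed $\omega_B$, different restrictions $\pi^{-1}|_B$ therefore give disjoint supports. Under $\bar p$, the permutation $\pi^{-1}$ is a semi-random shuffle on $[k]$ with visited set $B$. Lemma 3.1 gives
$$\Big\|\sum_\pi V_{\omega_B,\pi}\Big\|\le Z\,C^kk^{-|B|/2}\prod_{j\in B}\mathrm{WT}(\omega_j).$$

Finally we sum over $\omega_B$. Since $\pi^{-1}(B)$ is fixed, different endpoint *sets* $\{\omega_j(t):j\in B\}$ give disjoint supports. Each such set comes from at most $|B_1|!\le k^{|B_1|}$ endpoint vectors. By Cauchy–Schwarz, the total norm is at most
$$Z\,C^kk^{-|B|/2}\,k^{|B_1|/2}\prod_{j\in B_0}\beta a_{x_j}\prod_{j\in B_1}\|M_{x_j}\|.$$
Since $\beta a_z/\sqrt k\le4\eta_z$ for every $z$, this is at most
$$C^k\prod_{j\text{ plain}}\big(\|D_{x_j}\|+\eta_{x_j}\big)\prod_{j\text{ marked}}\eta_{x_j}.\tag{5.8}$$
Restoring the factor $q^{\tau t}$ proves (5.2). ∎

The proof also identifies the main term. Let $V^+$ be the matrix with rows $V_x^+$.

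**Corollary 5.2.** *Let $U=\emptyset$ and fix $k$. If $s\to\infty$, $s=O(\log n)$ and $n\|D\|^2=O(1)$, then, as matrices on $\Omega_k\times\Omega_k$,*
$$\|V^+-D^{\otimes k}\|=o(n^{-k/2}).$$

*Proof.* Now $\sum_z\eta_z^2=ke^{-s}/n=o(1/n)$. By (5.8), the terms with a marked line are negligible. The remaining term is $G$ multiplied by $(1-k/n)^tq^{-kt}=1+o(1)$. In Lemma 4.2 the terms with $S\ne\emptyset$ are negligible, and $\|D^\vartheta-D\|^2=o(1/n)$ by Step 2. ∎

## 6. Proof of Theorem 2

### 6.1 The upper bound

**Lemma 6.1.** *There is an absolute integer $C_0$ such that $d(t+C_0n)\le C\sqrt{H_t+e^{-s}}$ for every $L$ and $t$.*

*Proof.* Put $\Gamma=H_t+e^{-s}$, $U=U_t$ and $m=|U|$. If $ne^{-s}\le\sqrt\Gamma$, use (2.4). Otherwise $m\le\Gamma e^s\le n\sqrt\Gamma$ and $\sqrt\Gamma\ge1/n$. We shall condition on a little information, so as to turn the first $t$ steps into a delayed shuffle.

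**Releases.** Initially every position of $U$ is *waiting*. Call a time $u\le t$ *eligible* if it is neither the first nor the last visit to $L_u$ in $[1,t]$, and the preceding visit to $L_u$ was not a release. An eligible time $u$ is a *release* if $R_u$ is waiting; that position then stops waiting. Let $v_x$ be the release time of $x\in U$, with $v_x=\infty$ if there is none.

At most $2n$ times are ineligible. So for $u\le t$,
$$\mathbb P(v_x>u)\le q^{u-2n}\le16e^{-u/n}.\tag{6.1}$$
Let $\mathcal G$ be the event that all of $U$ is released and $\sum_{x\in U}e^{v_x/2n}\le\delta n$. By (6.1) and Markov's inequality,
$$\mathbb P(\mathcal G^c)\le16me^{-s}+Cm/n\le C(\Gamma+\sqrt\Gamma).$$

Condition on the release times $(v_x)$, and assume $\mathcal G$. The remaining $R_u$ are independent. They are uniform on $[n]$ at ineligible times, and uniform on the non-waiting positions at eligible times.

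Let $g_u$ be the ordered product of the release transpositions up to time $u$. Then $g_t^{-1}\sigma_t$ is the ordered product of the transpositions $(g_u^{-1}L_u\;\,g_u^{-1}R_u)$ over the $t-m$ non-release times. Write $L'_u=g_u^{-1}L_u$.

The sequence $L'$ visits each $x\notin U$ at the time of the first visit of $L$ to $x$. It first visits each $x\in U$ at the time of the next visit of $L$ to $L_{v_x}$ after $v_x$. By eligibility, that time exists and is not a release. Also, $g_u$ fixes every waiting position. So $g_t^{-1}\sigma_t$ is a delayed shuffle, in which $u_x$ is the number of non-release times before $v_x$. By (6.1),
$$\mathbb E[\alpha;\mathcal G]\le C\sum_{x\in U}\mathbb E\big[e^{-1.8(t-v_x)/n};\,v_x\le t\big]\le Cme^{-s}\le C\Gamma.\tag{6.2}$$

**The one-card matrix $D'$ of $L'$.** Set the jump weight to zero at each release, and at the preceding visit to the same position. This affects at most $2m$ times.

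A stall-free path is specified by its jump times, subject to leaving each position before the next visit to it. For a start $x\notin U$, and after each jump that is still allowed, that next visit occurs at the same time for $L$ and for $L'$. So the stall-free paths of nonzero weight from $x\notin U$ correspond under $\omega'(u)=g_u^{-1}\omega(u)$.

Applying (4.3) to both $L$ and $L'$, and using $q^{-m}\le4$, we get
$$\|D'_x\|^2\le C\|(D_t)_x\|^2+Cme^{-1.8s}/n^2\qquad(x\notin U).$$
The bound (4.2) handles the rows $x\in U$ of $D'$ and the diagonal entries $D_t(x,x)$ with $x\notin U$. Hence $n\|D'\|^2\le C\Gamma$.

**Conclusion.** Let $\nu$ be the law of the delayed shuffle. By (5.3), $\chi_k(\nu)\le[C(\Gamma+\alpha)]^k$ for $k\le\delta n$. Also $|\hat\nu(\mathrm{sgn})|=\prod_u(1-2/n_u)\le Ce^{-2s}$.

Pointwise, $\nu$ is at most $\prod_u(n/n_u)$ times the law of the ordinary shuffle with sequence $L'$. By (5.1), this factor is at most $\exp(2\sum_xu_x/n)\le e^n$. Lemma 3.1 therefore gives $n!\|\nu\|^2\le C^n$. By (2.2), after $C_0n$ further steps the levels above $\delta n$ contribute at most $C^ne^{-2\delta C_0n}\le e^{-2n}$, provided $C_0$ is large.

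Multiplication by $g_t$ does not change any $\chi_k$. By (2.1), the conditional distance at time $t+C_0n$ is thus at most $C\sqrt{\Gamma+\alpha}$; this bound is trivial unless $\Gamma+\alpha$ is small. Averaging and using (6.2) completes the proof. ∎

### 6.2 The lower bound

We use a linear test statistic, as in [16, 11, 10], and bound its variance with a martingale.

**Lemma 6.2.** *For $A\subseteq[n]$, put $h_A=n\sum_{x\in A}\sum_{y\ne x}D_t(x,y)^2$. The law of $\sigma_t|_A$ is at distance at least $1-C/h_A$ from uniform. Moreover, $d(t)\ge1-C/H_t$.*

*Proof.* Let $b(x,y)=nD_t(x,y)$ for $x\in A$ and $y\ne x$, and let $b(x,y)=0$ otherwise. Then $\|b\|^2=nh_A$. Put $S(\sigma)=\sum_xb(x,\sigma(x))$. Its means under the shuffle and under the uniform law differ by $h_A$. Its variance under the uniform law is at most $\|b\|^2/(n-1)\le2h_A$ [8]. By Chebyshev's inequality, it suffices to show that $\operatorname{Var}S(\sigma_t)\le Ch_A$.

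Let $\tilde b$ be $b$ with its row means subtracted; this changes $S$ by a constant. Put
$$\phi^x_u(z)=\mathbb E[\tilde b(x,\sigma_t\sigma_u^{-1}(z))].$$
The projection property (4.1) gives
$$\|\phi_u^x\|\le q^{t-u}\|b_x\|,\qquad\sum_u\phi^x_u(L_u)^2\le\|b_x\|^2 .$$
Since $|\tilde b(x,x)|\le\|b_x\|/\sqrt n$, the bound (4.2) on the interval $(u,t]$ gives $\phi^x_u(x)^2\le C\|b_x\|^2/n$.

Consider the martingale $\sum_x\phi_u^x(\sigma_u(x))$. Let $x$ and $x'$ be the cards at $L_u$ and $R_u$ just before step $u$. Up to a term that does not depend on $R_u$, the increment at step $u$ is
$$\phi_u^x(R_u)+\phi_u^{x'}(L_u)-\phi_u^{x'}(R_u).$$
Writing $Q_u(x,z)=\mathbb P(\sigma_{u-1}(x)=z)$, we obtain
$$\operatorname{Var}S(\sigma_t)\le\frac3n\sum_x\sum_u\Big[Q_u(x,L_u)\|\phi_u^x\|^2+\phi_u^x(L_u)^2+\sum_zQ_u(x,z)\phi_u^x(z)^2\Big].$$
By (4.2), $Q_u(x,z)\le C/n+q^{u-1}\mathbf 1_{z=x\in U_{u-1}}$. Also $L_u=x\in U_{u-1}$ holds for at most one $u$. So for each $x$, each of the three terms sums over $u$ to at most $C\|b_x\|^2$. Hence the variance is at most $Ch_A$.

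For the last assertion, it remains to treat the case where $|U_t|e^{-s}$ is large, which forces $s\le\log n$. Count the positions of $U_t$ that the right hand never chooses. This count has mean $|U_t|q^t\ge c|U_t|e^{-s}$. By negative correlation, its variance is at most its mean. All these positions are fixed points of $\sigma_t$, whereas a uniform permutation has one fixed point on average. The inequalities of Chebyshev and Markov give $d(t)\ge1-C/(|U_t|e^{-s})$. ∎

### 6.3 The window

We claim that
$$H_{t+u}\le C(1+H_t)e^{-u/n}.\tag{6.3}$$
By (4.2), the rows $x\notin U_t$ satisfy $n\sum_x\|(D_t)_x\|^2\le H_t+C$. By (4.1), each step multiplies the norm of each row by at most $q$. By (4.2) again, the off-diagonal entries in the rows $x\in U_t$ contribute at most $C|U_t|e^{-1.8(t+u)/n}$ to $H_{t+u}$. Since $U_{t+u}\subseteq U_t$, the claim follows.

Theorem 2 is trivial for bounded $r$, so let $r\ge C_0$. If $t\ge t_*+rn$, then (6.3) gives $H_{t-C_0n}\le Ce^{-r}$, and Lemma 6.1 gives $d(t)\le Ce^{-r/2}$. If $t\le t_*-rn$, then $1<H_{t_*-1}\le C(1+H_t)e^{-r}$, and Lemma 6.2 gives $d(t)\ge1-Ce^{-r}$. ∎

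## 7. The Gaussian profile

As in Teyssier's work on random transpositions [14], we reduce to finitely many levels and then identify each of them.

**Proposition 7.1.** *Suppose that $n\to\infty$, $t/n\to\infty$, and every position is visited by time $t-C_0n$. Then*
$$d(t)=2\Phi\big(\tfrac12\sqrt{H_t}\big)-1+o(1).$$

*Proof.* Pass to a subsequence along which $H_t\to h\in[0,\infty]$. Lemma 6.2 handles $h=\infty$. Otherwise put $b=nD_t$. This matrix has zero row and column sums. By (4.2), $\max|b|\to0$ and $\|b\|^2/n\to h$.

Let $f$ be the density of $\sigma_t$ with respect to the uniform law, and work in $L^2$ of that law. Let $f_k$ be the component of $f$ in the representations with $\lambda_1=n-k$. We have three bounds:

- The levels above $\delta n$ contribute $o(1)$, by Lemma 3.1 and (2.2).
- For some $k_0$, we have $\chi_k\le2^{-k}$ whenever $k_0\le k\le\delta n$, by (5.3).
- For each fixed $k\ge0$, the representations with $\lambda_1'=n-k$ contribute $o(1)$. For $k\ge1$ this is due to the factor $q^{2t}$ in (5.2).

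Hence
$$\lim_{m\to\infty}\limsup_{n\to\infty}\Big\|f-\sum_{k\le m}f_k\Big\|_{L^2}=0.\tag{7.1}$$
If $h=0$, then (5.3) gives $f_k\to0$ for each $k\ge1$, and we are done. So assume $h>0$. Then $s=O(\log n)$, by (4.2).

Let $S=\sum_xb(x,\sigma(x))$, with $\sigma$ uniform. Since $\max|b|\to0$ and $\|b\|^2/n\to h$, Hoeffding's combinatorial central limit theorem [8] shows that $S$ converges in law to $Z\sim N(0,h)$. All moments converge too, by the Bernstein inequality for permuted sums [2]:
$$\mathbb P(|S|\ge u)\le C\exp\Big(-\frac{cu^2}{\|b\|^2/n+u\max|b|}\Big).$$
Let $\mathrm{He}_k$ be the monic orthogonal polynomials for $N(0,h)$, so that $\mathbb E\,\mathrm{He}_k(Z)^2=k!\,h^k$. We show that, for each fixed $k\ge1$,
$$\|f_k-\mathrm{He}_k(S)/k!\|_{L^2}\to0.\tag{7.2}$$

Let $\Pi$ be the orthogonal projection onto $W_k$, and let $\partial_j$ denote summation over coordinate $j$. On $\mathbb R^{\Omega_k}$, direct computation gives
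$$\sum_{i<i'}\big((i\,i')-1\big)=\sum_j\partial_j^*\partial_j-kn+O_k(1).$$
On the representations with $\lambda_1=n-l$, the left side acts as the scalar $-ln+O_k(1)$ [4]. So, for large $n$, the space $W_k$ is exactly the part with $l=k$, and
$$\|v-\Pi v\|^2\le\frac2n\sum_j\|\partial_jv\|^2\qquad(v\in\mathbb R^{\Omega_k}).$$

Let $Y$ be the restriction of $b^{\otimes k}$ to $\Omega_k\times\Omega_k$. Since $\max|b|\to0$, we have $\|Y\|^2\sim(nh)^k$. Since the rows of $b$ sum to zero, $\|\partial_jY_x\|\le k\prod_i\|b_{x_i}\|$. Therefore $\|Y\Pi\|^2\sim(nh)^k$.

For a matrix $X$, put $\Psi(X)(\sigma)=\sum_{x\in\Omega_k}X(x,\sigma x)$. For $\lambda=(n-k,\bar\lambda)$, the hook formula gives $d_\lambda\sim n^kd_{\bar\lambda}/k!$. Schur orthogonality then gives $\|\Psi(X\Pi)\|_{L^2}=O_k(n^{-k/2}\|X\|)$. We also have $T^+\Pi=V^+\Pi$. By Fourier inversion and Corollary 5.2, with errors in $L^2$,
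$$f_k=\frac{n^k}{k!}\Psi(T^+\Pi)+o(1)=\frac{\Psi(Y\Pi)}{k!}+o(1),\qquad\|f_k\|_{L^2}^2\sim\frac{n^k}{k!}\|T^+\Pi\|^2\to\frac{h^k}{k!}.$$

Now $\mathrm{He}_k(S)-\Psi(Y)$ is a sum of functions that each depend on fewer than $k$ cards. So $\Psi(Y\Pi)$ is the orthogonal projection of $\mathrm{He}_k(S)$ onto the representations with $\lambda_1=n-k$. The squared norms of both functions tend to $k!\,h^k$. Their difference therefore tends to zero, which proves (7.2).

Finally, $\sum_k\mathrm{He}_k(Z)/k!=e^{Z-h/2}$ in $L^2$. So (7.1) and (7.2) give
$$d(t)\to\tfrac12\,\mathbb E|e^{Z-h/2}-1|=2\Phi(\sqrt h/2)-1.\qquad∎$$

## 8. Proof of Theorem 1

### 8.1 One card

The characteristic equation below was found in [11]. We need the full spectral expansion.

Modulo constants, $q^{-1}P^{(i)}$ replaces $f(i)$ by the average of the other $n-1$ values. Relabel the positions so that the operators act on $f$ in the order $1,2,\ldots$. After $t$ steps, the values are $g_{t+1},\dots,g_{t+n}$, where
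$$g_u=f(u)\quad(u\le n),\qquad g_u=\frac1{n-1}\sum_{j=1}^{n-1}g_{u-j}\quad(u>n).$$

Put $p(z)=\frac1{n-1}\sum_{j=1}^{n-1}z^j$ and $\sum_{j\ge0}r_jz^j=1/(1-p(z))$. Let $\mathcal Z$ be the set of roots $z\ne1$ of $p(z)=1$, and write $w=n(z-1)$. These roots satisfy
$$|z|\ge1,\qquad z^n=1+w,\qquad zp'(z)=n.$$
In particular they are simple. Since $p'(1)=n/2$, partial fractions give $r_j=\frac2n+\frac1n\sum_{z\in\mathcal Z}z^{-j}$.

For $f=\mathbf 1_{\{y\}}$ and $u\ge2n$, the recursion gives $g_u=\frac1{n-1}\sum_{v=n+1}^{n+y-1}r_{u-v}$. Sum the geometric series and subtract the mean over $t<u\le t+n$, using $\frac1n\sum_{i=0}^{n-1}z^i=1$. For $t\ge2n$ this gives, up to reordering the rows and the columns,
$$D_t(i,j)=\frac{q^t}{n-1}\sum_{z\in\mathcal Z}\frac{z^{1-t}}w(z^i-1)(z^j-1),\qquad0\le i,j<n.\tag{8.1}$$

The solutions $g_u=z^{-u}$ show that the numbers $1/(1+w)$ are distinct eigenvalues of $q^{-n}D_n$. By Schur's inequality and (4.2),
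$$\sum_{z\in\mathcal Z}|1+w|^{-2}\le\|q^{-n}D_n\|^2\le C.\tag{8.2}$$

The numbers $w$ solve $(1+w/n)^n=1+w$, and the limiting equation is $e^w=1+w$. Its only real solution is the double root $0$, and its other roots are simple. A root $x+\mathrm iy$ with $y>0$ satisfies
$$e^x=y/\sin y>1,\qquad y\cot y=1+x,\qquad y^2=e^{2x}-(1+x)^2.$$
So $y>2\pi$, and $y$ increases with $x$. The function $\log(y/\sin y)+1-y\cot y$ increases from $-\infty$ to $\infty$ on $(2\pi,3\pi)$. Its unique zero there gives the root $\zeta$ computed in [11].

Every root satisfies $|1+w|=e^{\operatorname{Re}w}$. So we can choose $\xi'>\xi$ such that $0,\zeta,\bar\zeta$ are the only roots in the disc $|1+w|\le e^{\xi'}$. By Rouché's theorem, the only values of $w$ from $\mathcal Z$ in this disc are $\zeta+O(1/n)$ and its conjugate. By (8.2), for $s\ge5$ all other roots contribute to (8.1) at most
$$\frac{Ce^{-s}}n\sum|1+w|^{3-s}\le\frac Cn\,e^{-(1+\xi')s}.$$
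Put $\varphi(x)=e^{\zeta x}-1$. For $5\le s\le\sqrt n$, we conclude that
$$nD_t(i,j)=2\operatorname{Re}\Big[\frac{e^{-(1+\zeta)s}}\zeta\,\varphi\Big(\frac in\Big)\varphi\Big(\frac jn\Big)\Big]+O\Big(e^{-(1+\xi)s}\Big(e^{-cs}+\frac sn\Big)\Big).\tag{8.3}$$

The relation $e^\zeta=1+\zeta$ gives $\int_0^1\varphi^2=\zeta/2$ and $\int_0^1|\varphi|^2=|\zeta|^2/(2\xi)$. Squaring (8.3) and summing,
$$H_t=h_n(t)\big(1+O(e^{-cs}+s/n)\big).\tag{8.4}$$

### 8.2 The whole deck

If $t=\frac{n\log n}{2(1+\xi)}+O(n)$, the formula in Theorem 1(a) follows from (8.4) and Proposition 7.1. Since $d$ is nonincreasing and $h_n(t)\asymp ne^{-2(1+\xi)s}$, the formula holds uniformly in $t$. The estimate for $t_{\rm mix}(\varepsilon)$ follows.

### 8.3 Any number of cards

By averaging, some set $A$ of $K$ cards has $h_A\ge KH_t/n$. By (8.4), this is at least $cKe^{-2(1+\xi)s}$ for $C\le s\le\sqrt n$. Lemma 6.2 then gives the lower bound in (b). For $K>\delta n$, the upper bound follows from (a).

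Now let $|A|=K\le\delta n$. The distance of $\sigma_t|_A$ from uniform equals that of $\sigma_t\rho$, where $\rho$ is an independent uniform permutation of $A^c$. For this permutation only the representations with $\lambda_1\ge n-K$ contribute to (2.1). Its $k$-card operator is $\Pi_AT^+$, where $\Pi_A$ averages over $\rho$.

Let $k\le K$, $f\in W_k$ and $g=\Pi_Af$. Then $g\in W_k$, and $g=f$ on $A^k$. Fix distinct values for all coordinates except the $j$th. The function $g$ is constant over the admissible values $x_j\notin A$, and there are at least $K$ of these. Its sum over all $x_j$ is zero. So Cauchy–Schwarz gives
$$\sum_{x_j\notin A}g(x)^2\le\sum_{x_j\in A}g(x)^2 .$$
Applying this to each coordinate gives $\|\Pi_Af\|^2\le2^k\sum_{x\in A^k}f(x)^2$.

By (5.2) and (8.3), level $k$ therefore contributes at most
$$\binom nk2^k\sum_{x\in A^k\cap\Omega_k}\|V_x^+\|^2\le\Big[C\big(Ke^{-2(1+\xi)s}+e^{-s}\big)\Big]^k .$$
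At $s=\frac{\log K}{2(1+\xi)}+r$, the sum over $k$ is $O(e^{-r})$ for large fixed $r$. This proves (b). ∎

## 9. Proof of Theorem 3

(a) Let $D$ be the matrix $D_n$ for one sweep in the order $1,\dots,n$. By (4.2), $\|D\|\le C$. A sweep in uniformly random order has the matrix $QDQ^{\mathsf T}$, where $Q$ is a uniform permutation matrix. The matrices of successive sweeps multiply.

By Schur's lemma, $\mathbb E[QDD^{\mathsf T}Q^{\mathsf T}]$ acts on mean-zero vectors as the scalar $\|D\|^2/(n-1)$. Averaging over the orders of the first three sweeps gives
$$\mathbb E\,H_{3n}\le\frac{n\|D\|^6}{(n-1)^2}\le\frac Cn .$$
By (6.3) and Lemma 6.1, $d(t)\le C\sqrt{1+H_{3n}}\,e^{-t/2n}$ for all $t$. Markov's inequality gives the first assertion. Convexity of total variation and Jensen's inequality give the second.

(b) Take $L_t=1$ for $t\le T_n$, and continue with a sequence that satisfies the bound in (a). Then $d(T_n+rn)\le Ce^{-r/2}$. For $0\le t\le T_n-rn$ we have $H_t\ge(n-1)e^{-s}\ge e^r/2$, and Lemma 6.2 gives the lower bound. ∎

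**Remark.** This construction also answers Pymar's question of whether the constants for partial and full mixing can differ. Take $T_n=\lfloor\frac12n\log n\rfloor$ and $K=\lceil\log n\rceil$. The full mixing time is $(\frac12+o(1))\,n\log n$. The $K$-card mixing time is that of the shuffle with $L_t\equiv1$, which is $(1+o(1))\,n\log K$ by [12, Theorem 3].
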